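\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathtools,fullpage,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}

\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\med}{med}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GHD}{\mathrm{GHD}}
\newcommand{\Rec}{\mathrm{Rec}}

\title{Disambiguations of Gap Hamming Distance:\\ the Exponent Is $2/3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\vspace{-3em}

\begin{abstract}
Alice and Bob hold $n$-bit strings that are promised to differ in at most $n/3$ or at least $2n/3$
coordinates. Dahiya et al.\ showed that every total function separating these two cases needs
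$\Omega(n^{2/3})$ bits of randomized communication, and the true bound was conjectured to be linear.

We disprove the conjecture by constructing such a function of complexity $n^{2/3+o(1)}$. We also
strengthen the lower bound so that it captures the dependence on the gap. For the thresholds
$(1\pm\eps)n/2$, with $\eps$ anywhere between $n^{-1/2}$ and a constant, the pseudo-deterministic
complexity is at least $\Omega((n/\eps)^{2/3})$ and at most $(n/\eps)^{2/3}n^{o(1)}$.
\end{abstract}

\section{Introduction}

For $x,y\in\{\pm1\}^n$ at Hamming distance $\dist(x,y)$ and a gap $\eps\in(0,1)$, the \emph{Gap
Hamming Distance problem} is the partial function
\[
  \GHD_{n,\eps}(x,y)=
  \begin{cases}
    0 & \text{if } \dist(x,y)\le(1-\eps)n/2,\\
    1 & \text{if } \dist(x,y)\ge(1+\eps)n/2.
  \end{cases}
\]
With public coins, sampling solves it with $O(\eps^{-2})$ bits. A total Boolean function that extends
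a partial one is called a \emph{disambiguation} of it. We determine the randomized communication
complexity of the cheapest disambiguation of $\GHD_{n,\eps}$, up to a factor $n^{o(1)}$.

\begin{theorem}\label{thm:main}
Fix $\eps_0<1$ and $\eta>0$, and let $n^{-1/2}\le\eps\le\eps_0$.
\begin{enumerate}[label=(\alph*)]
  \item Some disambiguation of $\GHD_{n,\eps}$ has randomized communication complexity
    $O_\eta\bigl((n/\eps)^{2/3}n^{\eta}\bigr)$.
  \item Every disambiguation of $\GHD_{n,\eps}$ has randomized communication complexity
    $\Omega_{\eps_0}\bigl((n/\eps)^{2/3}\bigr)$.
\end{enumerate}
\end{theorem}

The best previous lower bound for a constant gap was $\Omega(n^{2/3})$, proved by Dahiya, G\"o\"os,
Harms, Hatami, Hatami, Lovett, and Yuan~\cite{DGH}. G\"o\"os et al.~\cite{GHR} conjectured that the
answer for $\eps=1/3$ is $\Omega(n)$. Chen, Chakraborty, Pavan, and Vinodchandran~\cite{CCPV} proved
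this for one-way protocols and left open whether interaction can achieve $o(n)$. Part~(a) refutes the
conjecture and shows that the exponent in~\cite{DGH} is optimal. Part~(b) interpolates between the
bound of~\cite{DGH} and the linear bound at $\eps=\Theta(n^{-1/2})$, which holds even for the partial
function~\cite{CR}. We do not know whether the factor $n^{\eta}$ can be removed.

\paragraph{Pseudo-deterministic communication.}
A randomized protocol for a search problem is \emph{pseudo-deterministic}~\cite{GG} if each input has
one valid answer that the protocol returns with probability at least $2/3$. Our proof of part~(a)
produces a pseudo-deterministic estimate of the distance. Conversely, comparing an estimate of error
$\eps n$ with $n/2$ disambiguates $\GHD_{n,3\eps}$. This gives the following.

\begin{corollary}\label{cor:estimate}
For $n^{-1/2}\le\eps\le1/4$, the pseudo-deterministic communication complexity of estimating
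$\dist(x,y)$ to within $\eps n$ is at least $\Omega((n/\eps)^{2/3})$ and at most
$(n/\eps)^{2/3}n^{o(1)}$.
\end{corollary}

The upper bound extends to other problems by a known reduction (see~\cite{GHR}). Suppose that a
partial function on $n$-bit inputs has a protocol of cost $c$. By Newman's argument~\cite{New}, there
are $O(n)$ deterministic protocols of cost $c$, at least $60\%$ of which are correct on each promised
input. The output of each is a sum of $2^c$ products $\alpha(x)\beta(y)$ of Boolean functions. With
$\alpha'=2\alpha-1$ and $\beta'=2\beta-1$, we have
$4\alpha\beta=\langle(1,\alpha',1,\alpha'),(1,1,\beta',\beta')\rangle$. So the fraction of accepting
protocols equals $2^c\langle x',y'\rangle/n'$, for locally computable sign vectors $x',y'$ of length
$n'=O(2^cn)$. It suffices to estimate $\dist(x',y')$ to within $2^{-c}n'/40$.

\begin{corollary}\label{cor:all}
Every partial Boolean function on $n$-bit inputs with randomized communication complexity $o(\log n)$
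has a disambiguation of randomized communication complexity at most $n^{2/3+o(1)}$.
\end{corollary}

Thus no Boolean promise problem improves the exponent in the $O(1)$ versus $\Omega(n^{2/3})$ separation
of~\cite{DGH}.

\paragraph{Parity decision trees.}
A protocol can simulate a parity decision tree, so part~(b) also holds for randomized parity decision
trees that disambiguate Gap Majority with gap $\eps$. Gavinsky~\cite{Gav} studied this question for a
constant gap. Our protocol is not a parity decision tree, and part~(a) says nothing about that model.

\paragraph{Sources of the techniques.}
The upper bound is a hardness-versus-randomness argument~\cite{NW} in which the hard object is computed
from the input, as in the work of Chen and Tell~\cite{CT}. An iterated argument of this kind gave the
pseudo-deterministic construction of primes in~\cite{CLORS}. We use the polynomial encoding of inner
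products due to Aaronson and Wigderson~\cite{AW}. Lemma~\ref{lem:sample} adapts the Reed--Muller
generator of Ta-Shma, Zuckerman, and Safra~\cite{TZS} and its reconstruction procedure; see
also~\cite{SU}. The main new ingredient is the recursion in Lemma~\ref{lem:estimator}. The lower bound
refines the argument of~\cite{DGH}, which builds on~\cite{Gav}, and it considers opposite correlations
together, as in~\cite{CR}.

\paragraph{Notation.}
Logarithms are binary. We work with the correlation
\[
  w=w(x,y)\coloneqq\langle x,y\rangle/n=1-2\dist(x,y)/n,
\]
so $\GHD_{n,\eps}$ is $0$ when $w\ge\eps$ and $1$ when $w\le-\eps$. A \emph{block} is a multiset $S$ of
coordinates, and $w(S)$ denotes the average of $x_iy_i$ over $i\in S$. The median of a list of even
length is its lower middle element.

\section{Proof overview}

\paragraph{The upper bound.}
The players sample coordinates using bits derived from their input. Cutting $x$ and $y$ into $T$ pieces
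and interpolating gives a polynomial $Q$ with about $T$ coefficients. It determines $w$, and each of its
values costs about $n/T$ bits to compute. We let $Q$ select a sample, and call the resulting estimate
$u(Q)$. This is a deterministic function of the input. It can be far from $w$, but in that case
Lemma~\ref{lem:sample} recovers all of $Q$ from a few of its values, and the error can be corrected.

The hard case is therefore an accurate estimate that lies near the threshold we compare it with. To
handle it, substitute $b$ different values for one variable of $Q$, obtaining $Q_1,\dots,Q_b$. Compare
each $u(Q_i)$ with its own threshold $\theta_i$, and take the majority. If the thresholds are well
separated, at most one is close to $w$. For every other $i$, either $u(Q_i)$ is accurate and the
comparison can be predicted, or $Q_i$ is recovered. So only one $Q_i$ has to be computed in full. If the
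majority is badly wrong, then half of the $Q_i$ are recovered, and they determine $Q$.

Repeating this gives a tree with about $T$ leaves, whose thresholds are about $\eps/T$ apart. One leaf
costs $n/T$ bits for its polynomial and $T^2/\eps^2$ bits for its sample. These costs balance at
$(n/\eps)^{2/3}$. The obstacle is that many inaccurate estimates may lie next to their thresholds at
once, and we cannot afford to read all their samples. We therefore encode the contents of these samples
in a second polynomial $Z$, and take a further sample selected by $Z$ and $Q$ together.
\begin{enumerate}
  \item If the new estimate disagrees with $u(Z)$, one of the two is inaccurate. This reveals $Z$, and
    hence the outcomes of all the old samples.
  \item If it disagrees with $u(Q)$, then $Q$ is revealed. The function may then use $u(Q)$ directly
    and ignore the old samples.
\end{enumerate}
Only a few leaves escape both cases (Claim~\ref{cl:jumps}). The comparisons between estimates must
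themselves be pseudo-deterministic. For this we use the construction recursively on $Z$, which encodes
much less data than $Q$.

\paragraph{The lower bound.}
Given a protocol of cost $d$, we alternate between planting a correlation of order $d^{-1/2}$ and
passing to a rectangle, as in~\cite{DGH}. We track the mean and the variance of $w$, and show that each
round raises the mean by $\Omega(d^{-1/2})$ until $\Omega(n)$ bits of entropy have been lost. The promise
allows only $O(1+\eps\sqrt d)$ rounds, and each rectangle costs $O(d)$ bits of entropy. For small $\eps$
this forces $d+\eps d^{3/2}=\Omega(n)$.

\section{Sampling with a shared polynomial}\label{sec:sample}

The following conventions apply in this section and the next. Fix an integer $K\ge2$, and put
\[
  L\coloneqq K^2,\qquad \Lambda\coloneqq2^{L+2}K.
\]
Let $H$ be a fixed multiple of $\Lambda$, to be chosen last. Let $h$ be an integer with
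$n^{\Omega(1)}\le h\le n$, and put $B\coloneqq h^H$. Every polynomial comes with a specified constant
number of variables, accuracy parameters lie in $[n^{-O(1)},1]$, and $n$ is sufficiently large. We write
\[
  X\lesssim Y\quad\text{if}\quad X\le h^{c}\,Y\text{ for an integer $c$ that depends only on $K$.}
\]
In particular, $c$ depends neither on $H$ nor on the number of variables. Constants in $O(\cdot)$ may
depend on both. Every constant or polylogarithmic factor is at most $h$.

Statements about the outcome of a protocol are meant to hold with probability $1-n^{-\omega(1)}$ on each
input. Our protocols make polynomially many subroutine calls, each with fresh coins, so we analyse them
assuming that no call errs. A run that exceeds the stated cost is aborted.

An integer polynomial $Q$ is \emph{shared with length $v$} if $Q=\langle\mathbf a,\mathbf b\rangle$,
where Alice holds $\mathbf a$ and Bob holds $\mathbf b$. Here $\mathbf a$ and $\mathbf b$ are vectors of
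$v$ integer polynomials, of degree less than $h$ in each variable and with coefficients of $O(h\log n)$
bits. We call $Q$ \emph{known} if both players have $Q$ itself. If $Q$ is shared and has $m$ variables,
the players can make it known at cost $\lesssim h^mv$. They can also evaluate it at a point of $\F_p^m$
at cost $O(v\log p)$.

We form shared polynomials in three ways, none of which needs communication.
\begin{itemize}
  \item \emph{Encoding.} Suppose the players hold $\mathbf a_i,\mathbf b_i\in\Z^v$ for $i\in[h]^m$.
    Lagrange interpolation gives vectors of integer polynomials with $\mathbf a(i)=(h!)^m\mathbf a_i$ and
    $\mathbf b(i)=(h!)^m\mathbf b_i$. The shared polynomial $\langle\mathbf a,\mathbf b\rangle$ determines
    every $\langle\mathbf a_i,\mathbf b_i\rangle$. Shorter lists and vectors are padded with zeros.
  \item \emph{Restriction.} Replace the last variable by an integer in $[-2h,2h]$. Any $2h$ restrictions
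    at distinct integers determine the polynomial.
  \item \emph{Pairing.} For $Z$ and $Q$, both written in variables $t_1,t_2,\dots$, put
    $[Z,Q]\coloneqq Z+t_0Q$ with $t_0$ a new variable. The lengths add, and $[Z,Q]$ determines $Z$
    and~$Q$.
\end{itemize}
These operations will be nested to constant depth, so coefficients keep $O(h\log n)$ bits.

\begin{lemma}[Accurate or recoverable]\label{lem:sample}
Let $m\ge1$ and $\eps\le1$. To each integer polynomial $Q$ in $m$ variables and each input $(x,y)$ one
can assign a number $u_\eps(Q)\in[-1,1]$ with the following properties.
\begin{enumerate}[label=(\alph*)]
  \item $Q$ determines a list of $\lesssim h^m$ blocks $S$ of size $O(\eps^{-2})$, and their averages
    $w(S)$ determine $u_\eps(Q)$. In particular, for known $Q$, computing $u_\eps(Q)$ costs
    $\lesssim h^m/\eps^2$.
  \item If $Q$ is shared with length $v$, there is a protocol $\Rec_\eps(Q)$ of cost
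    $\lesssim v+h^m/\eps^2$ that either makes $Q$ known or reports failure. If it reports failure, then
    $|u_\eps(Q)-w|\le\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $k\coloneqq\lceil\log n\rceil+5$. Fix blocks $S_\alpha$, $\alpha\in\{\pm1\}^k$, of size
$\lceil72/\eps^2\rceil$ such that, for every input,
\begin{equation}\label{eq:sampler}
  \Pr_\alpha\bigl[|w(S_\alpha)-w|>\eps/3\bigr]\le1/4.
\end{equation}
Independent random blocks work. By Chebyshev's inequality, each deviates with probability at most $1/8$.
By Hoeffding's inequality, \eqref{eq:sampler} then fails with probability at most $e^{-2^k/32}<2^{-n}$ for
each of the $2^n$ strings $(x_iy_i)_i$.

\paragraph{Part (a).}
Let $q\coloneqq hk^3$, and let $p$ range over the primes in $(q,2q]$. Write the elements of $\F_p$ in
binary with $\lceil\log2q\rceil$ bits. For a bit string $\sigma$ of this length, put
$\chi_\sigma(t)\coloneqq(-1)^{\sigma\cdot t}$, so that
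$\E_\sigma[\chi_\sigma(t)\chi_\sigma(t')]=\mathbf 1[t=t']$. Let $\omega$ range over the $2m$
\emph{directions} $(c,c^2,\dots,c^m)\in\F_p^m$ with $c\in[2m]$. Any $m$ of them form a basis. For
$\xi\in\F_p^m$, evaluate $Q$ modulo $p$ and set
\[
  G_{p,\omega}(\xi,\sigma)\coloneqq\bigl(\chi_\sigma(Q(\xi+i\omega))\bigr)_{i=1}^k,
  \qquad
  u_\eps(Q)\coloneqq\med_p\ \med_\omega\ \med_{\xi,\sigma}\ w\bigl(S_{G_{p,\omega}(\xi,\sigma)}\bigr).
\]
The number of blocks used is at most $q\cdot2m\cdot(2q)^m\cdot4q\le h^{m+3}$.

\paragraph{Part (b): predictors.}
The players first sample an estimate $\hat w$ with $|\hat w-w|\le\eps/3$. Let
\[
  A(\alpha)\coloneqq\mathbf 1\bigl[|w(S_\alpha)-\hat w|>2\eps/3\bigr].
\]
Each value of $A$ costs $O(\eps^{-2})$ bits, and $\E_\alpha A\le1/4$ by \eqref{eq:sampler}. Call $\omega$
\emph{good for $p$} if $\E_{\xi,\sigma}A(G_{p,\omega}(\xi,\sigma))\ge1/2$, and call $p$ \emph{good} if at
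least $m$ directions are good for it. If $|u_\eps(Q)-w|>\eps$, then at least half of the primes are good.
We show how to find $Q\bmod p$ for a good prime $p$.

Put $\delta\coloneqq1/(16k)$. For a direction $\omega$, an index $i\in[k]$, and $\beta\in\{\pm1\}^k$,
define the \emph{predictor}
\[
  g(\xi,\sigma)\coloneqq\beta_i\,A\bigl(\chi_\sigma(Q(\xi-(i-1)\omega)),\dots,
  \chi_\sigma(Q(\xi-\omega)),\beta_i,\dots,\beta_k\bigr).
\]
Its \emph{advantage} is $\E_{\xi,\sigma}[g(\xi,\sigma)\chi_\sigma(Q(\xi))]$. Let $\pi_i$ be the
expectation of $A$ on a string whose first $i$ bits come from $G_{p,\omega}$ and whose other bits are
uniform. Averaged over $\beta$, the advantage equals $\pi_i-\pi_{i-1}$. If $\omega$ is good, then
$\pi_k-\pi_0\ge1/4$, so a random pair $(i,\beta)$ has expected advantage at least $4\delta$. Hence it has
advantage at least $2\delta$ with probability at least $2\delta$.

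We need a list-size bound. Let $g\colon\F_p^l\times\{0,1\}^{\lceil\log2q\rceil}\to[-1,1]$ be any function.
Suppose that $M$ distinct polynomials $P$ over $\F_p$ of total degree at most $2hm$ satisfy
$\E[g\cdot\chi_\sigma(P)]\ge\delta$. By the Schwartz--Zippel lemma, two of them agree on at most a
$2hm/p\le\delta^2/2$ fraction of the points. By Cauchy--Schwarz,
\begin{equation}\label{eq:list}
  \delta^2M^2\le\E\Bigl(\sum_P\chi_\sigma(P)\Bigr)^2\le M+\delta^2M^2/2,
  \qquad\text{so}\qquad M\le2/\delta^2.
\end{equation}

\paragraph{Part (b): one trial.}
Choose at random $m$ distinct directions $\omega_1,\dots,\omega_m$, a predictor $g_l$ for each $\omega_l$,
and an affine map $\Gamma\colon\F_p^2\to\F_p^m$. For $0\le l\le m$ and $\zeta\in\F_p^m$, the
\emph{$l$-slice at $\zeta$} is the polynomial
\[
  (s,z_1,\dots,z_l)\longmapsto Q\bigl(\zeta+\Gamma(s)+z_1\omega_1+\dots+z_l\omega_l\bigr)
\]
on $\F_p^{l+2}$. Its total degree is at most $2hm$. The players learn a $0$-slice by $p^2$ evaluations of
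$Q$. To learn the $l$-slice at $\zeta$, they learn the $(l-1)$-slices at $\zeta+z\omega_l$ for
$z=0,\dots,p-1$ in order. The first $k$ of these are learned recursively. Each later one is learned by the
following \emph{prediction step}.
\begin{itemize}
  \item Evaluate $g_l$ at all points of the new slice, for all $\sigma$. The values of $Q$ that this
    requires lie in the preceding $k$ slices.
  \item List the polynomials $P$ of total degree at most $2hm$ in the parameters of the slice that satisfy
    $\E[g_l\cdot\chi_\sigma(P)]\ge\delta$ there. Abandon the trial if there are none.
  \item While two candidates remain, evaluate $Q$ at a point where they differ, and discard a wrong one.
\end{itemize}
The trial learns the $m$-slice at $0$ in this way, which gives the values of $Q$ on all of $\F_p^m$. It uses
$k^m$ $0$-slices and at most $pk^m$ prediction steps. By \eqref{eq:list}, it evaluates $Q$ at most $h^3$
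times. It evaluates $A$ at most $pk^m\cdot p^{m+1}\cdot4q\le h^{m+4}$ times. So its cost is
$\lesssim v+h^m/\eps^2$.

Suppose that $p$ is good. With probability at least $4^{-m}(2\delta)^m$, all the $g_l$ have advantage at
least $2\delta$. Fix such predictors. The pairs $(l,\zeta)$ visited by the trial do not depend on $\Gamma$.
In a given prediction step, the advantage of $g_l$ restricted to the slice is an average over $s\in\F_p^2$
of a function of $\Gamma(s)$. This function takes values in $[-1,1]$ and has mean at least $2\delta$, and
the points $\Gamma(s)$ are uniform and pairwise independent. So the restricted advantage is below $\delta$
with probability at most $1/(\delta p)^2$. The sum of these probabilities over all steps is at most
$k^m/(\delta^2p)=o(1)$. If none of these events occurs, the true slice is on every list and is never
discarded. Thus the trial finds $Q\bmod p$ with probability $\Omega(k^{-m})$.

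\paragraph{Completing the proof.}
For each prime, run $k^{m+2}$ trials. Accept an outcome only if it is a polynomial of total degree at most
$2hm$ that agrees with $Q$ at $k^2$ fresh random points. Except with probability $n^{-\omega(1)}$, every
accepted outcome equals $Q\bmod p$, and every good prime has an accepted outcome. If fewer than half of the
primes have one, report failure. Otherwise these primes have product $2^{\Omega(q)}$, by Chebyshev's
estimate for the number of primes in $(q,2q]$. The coefficients of $Q$ have $O(h\log n)=o(q)$ bits, so the
Chinese remainder theorem gives $Q$. There are $\lesssim1$ trials in all.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}(a)}

We now construct an approximation $E(Q)$ to $u_\eps(Q)$ that can be computed without knowing $Q$. Like
$u_\eps(Q)$, it is a deterministic function of $Q$ and $(x,y)$.

The induction also records how $E(Q)$ could be computed if $Q$ were known. A \emph{program} for $E$ is a
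deterministic procedure that is given $Q$ and makes queries in rounds. A query of \emph{length} $s$ asks for
the inner product of two vectors in $\Z^s$ with entries of $O(h\log n)$ bits. The first vector is determined
by $x$, $Q$, and the answers from earlier rounds. The second is determined by $y$, $Q$, and the same answers.
At the end, $Q$ and the answers must determine $E(Q)$. Reading a block average is one example of a query.

\begin{lemma}[Recursive estimator]\label{lem:estimator}
Let $0\le j\le L$, $m>jH$, and $\eps\le1$, and put $N\coloneqq h^m$. For integer polynomials $Q$ in $m$
variables there is an estimator $E_{j,\eps}(Q)$ such that:
\begin{enumerate}[label=(\roman*)]
  \item $|E_{j,\eps}(Q)-u_\eps(Q)|\le3\eps$;
  \item $E_{j,\eps}$ has a program with $2^{j+1}-1$ rounds and $\lesssim N$ queries, each of length
    $\lesssim B^{2j}/\eps^2$;
  \item if $Q$ is shared with length $v$, the players can compute $E_{j,\eps}(Q)$ at cost
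    $\lesssim\kappa_jW_j(N,v,\eps)$, where $\kappa_0\coloneqq1$, $\kappa_j\coloneqq B^{2+2j/K}$ for
    $j\ge1$, and
    \[
      W_j(N,v,\eps)\coloneqq\frac{Nv}{B^j}+\frac{NB^{j+K+1}}{\eps^2}.
    \]
\end{enumerate}
\end{lemma}

\begin{proof}
For $j=0$, take $E_{0,\eps}\coloneqq u_\eps$. The players make $Q$ known and apply
Lemma~\ref{lem:sample}(a). Now assume the lemma for all indices up to $j<L$, and let $m>(j+1)H$. Put
\[
  r\coloneqq2^{j+1}-1,\quad j'\coloneqq\max\{j-K,0\},\quad b\coloneqq4h+1,\quad
  \tau\coloneqq\frac{\eps}{40(10h)^H},\quad\Delta_g\coloneqq20\tau(10h)^g.
\]
Then $b^H\lesssim B$, $1/\tau\lesssim B/\eps$, $\Delta_H=\eps/2$, and $2r/\Lambda\le1/K$.

\paragraph{The tree.}
Take the complete $b$-ary tree of height $H$, with leaves at height $0$. Label the children of each
internal node by $-2h,\dots,2h$. Place $Q$ at the root, and give each child the restriction of its parent's
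polynomial at the child's label. A node $\nu$ of height $g$ thus carries a polynomial $Q_\nu$ in $m-H+g$
variables. Write $u_\nu\coloneqq u_\tau(Q_\nu)$.

Let $\lambda$ be a node of height $g<H$, and let $a\in[r]$. Collect the round-$a$ queries of the programs
for $E_{j,\tau}(Q_\ell)$, over all leaves $\ell$ in the subtree of $\lambda$. By induction, there are at most
$h^{m_g}$ of them, where $m_g\coloneqq m-H+g+c$ and the integer $c\ge0$ depends only on $K$. Let
$Z_{\lambda,a}$ be their encoding, a polynomial in $m_g$ variables. We use two facts about it.
\begin{itemize}
  \item If $Q_\lambda$ and $Z_{\lambda,1},\dots,Z_{\lambda,a-1}$ are known, then $Z_{\lambda,a}$ is shared
    with length $\lesssim B^{2j+2}/\eps^2$.
  \item $Q_\lambda$ and $Z_{\lambda,1},\dots,Z_{\lambda,r}$ determine $E_{j,\tau}(Q_\ell)$ for every leaf
    $\ell$ in the subtree of $\lambda$.
\end{itemize}

\paragraph{Alarms.}
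A node $\nu$ \emph{watches} $\lambda$ if it is an ancestor of $\lambda$ at distance between $1$ and
$\Lambda$. In that case, put
\[
  e_{\lambda,a}\coloneqq E_{j',\tau}(Z_{\lambda,a}),\qquad
  V_{\lambda,a,\nu}\coloneqq u_\tau([Z_{\lambda,a},Q_\nu]),
\]
and say that $\nu$ \emph{opens} $(\lambda,a)$ if $|V_{\lambda,a,\nu}-e_{\lambda,a}|>5\tau$. Suppose that
$\mu$ equals or watches $\lambda$. Let $a(\lambda,\mu)$ be the least $a\in[r]$ such that no node above
$\lambda$, up to and including $\mu$, opens $(\lambda,a)$. If there is no such $a$, let
$a(\lambda,\mu)\coloneqq r+1$. This number does not decrease as $\mu$ moves up.

The edge from a node $\mu$ of height $g$ to its parent $\nu$ is a \emph{jump} if $|u_\mu-u_\nu|>3\Delta_g$.
A node $\nu$ has an \emph{alarm} if there are a jump from a child $\mu$ to $\nu$ and a node $\lambda$ in the
subtree of $\mu$, watched by $\nu$, such that $a\coloneqq a(\lambda,\mu)$ satisfies
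\begin{equation}\label{eq:alarm}
  a\le r,\qquad\nu\text{ does not open }(\lambda,a),\qquad|e_{\lambda,a}-u_\nu|>7\tau.
\end{equation}

\paragraph{The estimator and part (i).}
Given a threshold $\theta$ for the root, assign thresholds to the other nodes as follows. If $\mu$ has
height $g$, label $i$, and parent $\nu$, then $\theta_\mu\coloneqq\theta_\nu+4i\Delta_g$. A node $\nu$ of
height $g$ has the interval $J_\nu\coloneqq[\theta_\nu-\Delta_g,\theta_\nu+\Delta_g]$, which contains the
intervals of its children. Call $\nu$ \emph{live} if $u_\nu\in J_\nu$ and $\nu$ has no alarm. Define
\[
  f_\nu\coloneqq
  \begin{cases}
    \mathbf 1[u_\nu\ge\theta_\nu] & \text{if $\nu$ is not live},\\
    \mathbf 1[E_{j,\tau}(Q_\nu)\ge\theta_\nu] & \text{if $\nu$ is a live leaf},\\
    \text{the majority of $f_\mu$ over the children $\mu$} & \text{if $\nu$ is a live internal node}.
  \end{cases}
\]
Let $f(\theta)$ be the bit at the root. It is $1$ if $u_\tau(Q)>\theta+\eps/2$, and $0$ if
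$u_\tau(Q)<\theta-\eps/2$. A binary search over the multiples of $\eps/2$ in $[-3,3]$ therefore finds a
number $E'$ with $f(E')=1$ and $f(E'+\eps/2)=0$. This does not require $f$ to be monotone. We have
$|E'-u_\tau(Q)|\le\eps$. Set
\[
  E_{j+1,\eps}(Q)\coloneqq
  \begin{cases}
    E' & \text{if }|E'-u_\eps(Q)|\le3\eps,\\
    u_\eps(Q) & \text{otherwise}.
  \end{cases}
\]
This depends only on $Q$ and $(x,y)$, and it satisfies (i).

\paragraph{Part (ii).}
In the first $r$ rounds, run the programs of all the leaves in parallel. In one more round, evaluate each
$Z_{\lambda,a}$ on the grid $[2h]^{m_g}$, which determines it. In $r$ further rounds, run the programs for
all the $e_{\lambda,a}$, and read the blocks that define $u_\eps(Q)$, the $u_\nu$, and the
$V_{\lambda,a,\nu}$. The answers determine $f(\theta)$ for every $\theta$, and hence $E_{j+1,\eps}(Q)$.

There are $2r+1=2^{j+2}-1$ rounds, and every query has length
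$\lesssim B^{2j}/\tau^2\lesssim B^{2j+2}/\eps^2$. To count queries, charge those for $u_\lambda$,
$Z_{\lambda,a}$, $e_{\lambda,a}$, and $V_{\lambda,a,\nu}$ to $\lambda$, and charge each leaf for its program.
If $\lambda$ has height $g$ and $\nu$ watches it, then $Q_\nu$ has at most $m-H+g+\Lambda$ variables. Since
$\Lambda$ depends only on $K$, the node $\lambda$ is charged $\lesssim h^{m-H+g}$ queries. There are $b^{H-g}$
nodes of height $g$, so the total is $\lesssim N$.

\medskip
For part (iii) we need two claims.

\begin{claim}\label{cl:explore}
Suppose that $\nu$ watches $\lambda$, and that $Q_\nu$ and $Z_{\lambda,1},\dots,Z_{\lambda,a-1}$ are known,
where $a\le r$. Then the players can compute $e_{\lambda,a}$ and decide whether $\nu$ opens $(\lambda,a)$.
If it does, they learn $Z_{\lambda,a}$.
\end{claim}

\begin{proof}
The polynomial $Z_{\lambda,a}$ is shared, so the players compute $e_{\lambda,a}$ by induction. They run
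$\Rec_\tau$ on $Z_{\lambda,a}$ and on $[Z_{\lambda,a},Q_\nu]$. If both runs fail, then
$|V_{\lambda,a,\nu}-u_\tau(Z_{\lambda,a})|\le2\tau$, so by (i) the node $\nu$ does not open $(\lambda,a)$.
Otherwise $Z_{\lambda,a}$ is known. So is $Q_\nu$, and they compute $V_{\lambda,a,\nu}$ by
Lemma~\ref{lem:sample}(a).
\end{proof}

Suppose that $Q_\mu$ is known and that $\mu$ equals or watches $\lambda$. Then all polynomials on the path
between them are known. By applying Claim~\ref{cl:explore} along this path for $a=1,2,\dots$, the players
find $a(\lambda,\mu)$ and all $Z_{\lambda,a}$ with $a<a(\lambda,\mu)$. We call this \emph{exploring $\lambda$
from $\mu$}.

\begin{claim}\label{cl:jumps}
Consider a path of $\Lambda$ edges going up from $\lambda$, all of whose nodes are live. Suppose that it has
at least $2r+1$ jumps, and let $\mu^*$ be the lower end of the highest one. Then $a(\lambda,\mu^*)=r+1$.
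\end{claim}

\begin{proof}
Take two successive jumps on the path, first from $\mu$ to $\nu$ and then from $\mu'$ to $\nu'$. Suppose that
$a(\lambda,\mu)=a(\lambda,\nu')=a\le r$. Then also $a(\lambda,\mu')=a$, and neither $\nu$ nor $\nu'$ opens
$(\lambda,a)$. Neither has an alarm, so both $u_\nu$ and $u_{\nu'}$ are within $7\tau$ of $e_{\lambda,a}$.
On the other hand, $u_\nu$ and $u_{\mu'}$ both lie in $J_{\mu'}$. If $\mu'$ has height $g$, this gives
\[
  |u_{\nu'}-u_\nu|>3\Delta_g-2\Delta_g\ge20\tau,
\]
a contradiction. So $a(\lambda,\cdot)$ increases across every two successive jumps until it reaches $r+1$.
It starts at $1$, and the first $2r$ jumps form $r$ disjoint pairs.
\end{proof}

\paragraph{Part (iii): the protocol.}
We first show how to compute $f(\theta)$. Call a node \emph{known} if its polynomial is known. The
descendants of a known node are known. The players begin with three steps.
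\begin{enumerate}
  \item Sample $\hat w$ with $|\hat w-w|\le\tau$, and run $\Rec_\tau(Q_\nu)$ for every node $\nu$.
  \item Consider each node $\mu$ that is known after Step~1 and has a parent $\nu$, and each $\lambda$ in the
    subtree of $\mu$ that $\nu$ watches. Explore $\lambda$ from $\mu$. If $a\coloneqq a(\lambda,\mu)\le r$,
    run $\Rec_\tau([Z_{\lambda,a},Q_\nu])$. This polynomial is shared even if $\nu$ is not known.
  \item Whenever a node has at least $2h$ known children, interpolate its polynomial.
\end{enumerate}
Let $\nu$ be a node that is still unknown. By Step~1, $|u_\nu-w|\le\tau$. By Step~3, if $\nu$ is internal,
then most of its children are unknown. Moreover, $\nu$ has no alarm. Indeed, suppose that $\mu$ and $\lambda$
witness one. The jump gives $|u_\mu-w|>\tau$, so $\mu$ was known after Step~1. By \eqref{eq:alarm},
$|V_{\lambda,a,\nu}-u_\nu|>2\tau$. Hence $|V_{\lambda,a,\nu}-w|>\tau$, and Step~2 would have revealed $Q_\nu$.

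Next, for each node $\nu$, of height $g$ say, the players either determine $f_\nu$ or certify that $\nu$ is
live.
\begin{itemize}
  \item Suppose $\nu$ is known. They compute $u_\nu$, and $u_\mu$ for each child $\mu$. By exploring and by
    Claim~\ref{cl:explore}, they decide whether $\nu$ has an alarm. So they know whether $\nu$ is live, and
    they know $f_\nu$ if it is not.
  \item Suppose $\nu$ is unknown and $|\hat w-\theta_\nu|\le\Delta_g-2\tau$. Then $u_\nu\in J_\nu$, so $\nu$
    is live.
  \item Suppose $\nu$ is unknown and $\hat w>\theta_\nu+\Delta_g-2\tau$. We claim that $f_\nu=1$. Every
    unknown node $\mu$, including $\nu$, has $u_\mu>\theta_\nu+\Delta_g-4\tau\ge\theta_\nu+16\tau$. This
    proves the claim if $\nu$ is not live and, by (i), if $\nu$ is a live leaf. If $\nu$ is live and
    internal, each unknown child $\mu$ has
    \[
      u_\mu>\theta_\mu+2h\Delta_{g-1}-4\tau\ge\theta_\mu+\Delta_{g-1},
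    \]
    and so $f_\mu=1$. These children form a majority.
  \item Symmetrically, if $\nu$ is unknown and $\hat w<\theta_\nu-\Delta_g+2\tau$, then $f_\nu=0$.
\end{itemize}

To evaluate the root, it remains to find $E_{j,\tau}(Q_\ell)$ for the leaves $\ell$ whose whole path to the
root has been certified live. The players explore $\lambda$ from $\mu$ whenever $\mu$ is known and watches
$\lambda$. If $a(\lambda,\mu)=r+1$, this gives the values at all leaves in the subtree of $\lambda$. For each
leaf that is still needed, they run the protocol for $E_{j,\tau}(Q_\ell)$.

We count these remaining leaves. The lower end of every jump is known after Step~1, since the estimate at one
of its two ends is more than $\tau$ away from $w$. Cut the path of a remaining leaf into $H/\Lambda$ segments
of $\Lambda$ edges. By Claim~\ref{cl:jumps}, each segment has at most $2r$ jumps, so the path has at most
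$H/K$ jumps. If $\mu$ is a live child of $\nu$, has height $g$, and is not joined to $\nu$ by a jump, then
$|\theta_\mu-u_\nu|\le4\Delta_g$. Each node has at most three such children. Choosing first the positions of
the jumps and then the path from the root, we see that the number of remaining leaves is at most
\begin{equation}\label{eq:leaves}
  2^H\cdot3^H\cdot b^{H/K}\lesssim B^{1/K}.
\end{equation}

The players find $E'$ by computing $O(\log n)$ values of $f$. Finally, they run $\Rec_\tau(Q)$ and
$\Rec_\eps(Q)$. If both fail, then $|E'-u_\eps(Q)|\le\eps+\tau+\eps\le3\eps$, and the answer is $E'$.
Otherwise $Q$ is known, and they compute $u_\eps(Q)$ and apply the definition.

\paragraph{Part (iii): the cost.}
Let $W\coloneqq W_{j+1}(N,v,\eps)=Nv/B^{j+1}+NB^{j+K+2}/\eps^2$. There are three contributions.
\begin{itemize}
  \item \emph{The remaining leaves.} We have $W_j(N/B,v,\tau)\lesssim W$. By \eqref{eq:leaves}, these calls
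    cost $\lesssim B^{1/K}\kappa_jW$ in total.
  \item \emph{The values $e_{\lambda,a}$.} The tree has $\lesssim B$ nodes, each watched by at most $\Lambda$
    others, so there are $\lesssim B$ such calls. Since $h^{m_g}\lesssim N$, each costs
    \[
      \lesssim\kappa_{j'}\Bigl(\frac{NB^{2j+2-j'}}{\eps^2}+\frac{NB^{j'+K+3}}{\eps^2}\Bigr).
    \]
    The first fraction is at most $W$, because $j'\ge j-K$. If $j'\ge1$, the second is at most $W$ and
    $\kappa_{j'}=B^{2j/K}$. If $j'=0$, the second is at most $BW$ and $\kappa_{j'}=1$. In both cases the total
    is $\lesssim B^{2+2j/K}W$.
  \item \emph{Sampling $\hat w$ and the uses of Lemma~\ref{lem:sample}.} There are $\lesssim B$ of these. Each
    costs $\lesssim v+B^{2j+2}/\eps^2+NB^2/\eps^2$, which is $\lesssim W$ because $N\ge B^{j+1}$.
\end{itemize}
Each contribution is $\lesssim\kappa_{j+1}W$. The induction has only $L$ steps, so the hidden exponents still
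depend only on $K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Take $K\ge\max\{2,2/\eta\}$ and put $T\coloneqq(n\eps^2)^{1/3}$, so that
\[
  n/T=T^2/\eps^2=(n/\eps)^{2/3}.
\]
If $T\le n^\eta$, the players exchange their inputs and compute $w$ exactly. Otherwise let
$h\coloneqq\lfloor T^{1/(LH)}\rfloor$, so that $B^L=\Theta(T)$. Let $m\coloneqq LH+1$ and $N\coloneqq h^m$.
Cut $x$ and $y$ into $N$ pieces of length at most $v\coloneqq\lceil n/N\rceil$, and let $Q$ be the encoding
of the resulting pairs. Then $Q$ determines $w$. With $E\coloneqq E_{L,\eps/5}(Q)$, define
\[
  w^*(x,y)\coloneqq
  \begin{cases}
    E & \text{if }|E-w|\le4\eps/5,\\
    w & \text{otherwise}.
  \end{cases}
\]
This is a total function with $|w^*-w|<\eps$. Hence $\mathbf 1[w^*<0]$ is a disambiguation of
$\GHD_{n,\eps}$, and $(1-w^*)n/2$ is the estimate required in Corollary~\ref{cor:estimate}.

To compute $w^*$, the players compute $E$ and run $\Rec_{\eps/5}(Q)$. If this fails, then $|E-w|\le4\eps/5$
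by Lemma~\ref{lem:estimator}(i), so $w^*=E$. Otherwise they know $w$, and hence $w^*$. The cost is
\[
  \lesssim B^{2+2K}\Bigl(\frac nT+\frac{T^2B^{K+1}}{\eps^2}\Bigr)\lesssim B^{3K+3}(n/\eps)^{2/3}.
\]
The hidden factor is $h^c$ with $c$ depending only on $K$. We now choose $H\ge c$, which makes this factor at
most $B$. Since $B\le n^{1/(3K^2)}$, we have $B^{3K+4}\le n^{2/K}\le n^\eta$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}(b)}

A distribution on $\{\pm1\}^n$ has \emph{deficit at most $D$} if no point has probability above $2^{D-n}$. The
deficit of a product distribution on pairs $(x,y)$ is the larger of the deficits of its two factors. Uniform
strings $U,V\in\{\pm1\}^n$ are \emph{$\sigma$-correlated} if the pairs $(U_i,V_i)$ are independent and
$\E[U_iV_i]=\sigma$. We use two known results. The second is a form of Marton's coupling.

\begin{theorem}[Girish--Sinha--Tal--Wu {\cite[Theorem~1.5]{GSTW}}]\label{thm:gstw}
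The acceptance probabilities of a randomized protocol of cost $d$ on $\sigma$-correlated inputs and on
independent uniform inputs differ by $O(|\sigma|\sqrt d)$.
\end{theorem}

\begin{lemma}[{\cite[Lemma~3.1(a)]{DGH}}]\label{lem:coupling}
A random string $X\in\{\pm1\}^n$ of deficit at most $D$ can be coupled with a uniform string $U$ so that
$\E\dist(X,U)\le\sqrt{nD}$.
\end{lemma}

Let $F$ be a disambiguation of $\GHD_{n,\eps}$, and let $d\ge1$ be its randomized complexity with error
$10^{-6}$. Put $\rho\coloneqq c_0/\sqrt d$. The absolute constant $c_0\le10^{-13}$ is chosen so that the
difference in Theorem~\ref{thm:gstw} is at most $10^{-3}$ for $\sigma=\rho$. Call a product distribution
\emph{stable} if, under it,
\[
  \E F\ge1-10^{-3}\qquad\text{and}\qquad\Var w\le\rho^2.
\]

\begin{lemma}[Raising the correlation]\label{lem:raise}
Let $\xi$ be stable, with deficit $D\le10^{-8}n$ and $\E_\xi w=t$. Then there is a product distribution of
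deficit at most $D+1000\rho n$ under which $\Pr[F=1,\ w\ge t+\rho/2]\ge1/100$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:coupling} to the two factors of $\xi$, obtaining couplings $(X,U)$ and $(Y,V)$. Let
$\E_\sigma$ and $\Pr_\sigma$ refer to the following experiment: draw a $\sigma$-correlated pair $(U,V)$, and
then independently draw $X$ given $U$ and $Y$ given $V$. For $\sigma=0$, the pair $(X,Y)$ has distribution
$\xi$.

\paragraph{The first moment.}
Let $f(U)\coloneqq\E[X\mid U]/\sqrt n$ and $g(V)\coloneqq\E[Y\mid V]/\sqrt n$. These vector-valued functions
have $L_2$-norm at most $1$. In terms of their homogeneous Fourier parts,
\[
  \E_\sigma w=\sum_{i\ge0}\sigma^i\langle f^{=i},g^{=i}\rangle.
\]
By Cauchy--Schwarz, the coefficients of this polynomial in $\sigma$ have absolute values summing to at most
$1$. The function $\iota(U)\coloneqq U/\sqrt n$ is homogeneous of degree one and has norm $1$. By Jensen's
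inequality,
\[
  \|f^{=1}-\iota\|^2\le\|f-\iota\|^2\le4\E\dist(X,U)/n\le4\cdot10^{-4},
\]
and likewise for $g$. Therefore $\langle f^{=1},g^{=1}\rangle\ge0.96$, and
$\E_\rho(w-t)\ge0.96\rho-\rho^2\ge0.9\rho$.

\paragraph{The second moment.}
Apply the same expansion to $X\otimes X/n$ and $Y\otimes Y/n$. It shows that $\E_\sigma w^2$ is also a
polynomial in $\sigma$ whose coefficients have absolute sum at most $1$. So the nonconstant coefficients of
$\phi(\sigma)\coloneqq\E_\sigma(w-t)^2$ have absolute sum at most $3$. Since $\phi(-\rho)\ge0$, and the odd
powers cancel in $\phi(\rho)+\phi(-\rho)$,
\[
  \phi(\rho)\le\phi(\rho)+\phi(-\rho)\le2\phi(0)+6\rho^2\le8\rho^2.
\]
Let $\pi\coloneqq\Pr_\rho[w\ge t+\rho/2]$. By Cauchy--Schwarz, $0.9\rho\le\rho/2+\sqrt{8\rho^2\pi}$, so
$\pi\ge1/50$.

\paragraph{Completing the proof.}
Players holding $U$ and $V$ can draw $X$ and $Y$ privately and run the protocol for $F$. By
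Theorem~\ref{thm:gstw}, $\Pr_\rho[F=0]\le3\cdot10^{-3}$. Generate the $\rho$-correlated pair from a random set
$I$ that contains each coordinate independently with probability $\rho$, taking $U$ and $V$ uniform subject to
$U_I=V_I$. By Markov's inequality, $\Pr[|I|>1000\rho n]\le10^{-3}$. Hence
\[
  \Pr\nolimits_\rho\bigl[F=1,\ w\ge t+\rho/2,\ |I|\le1000\rho n\bigr]\ge1/100.
\]
Fix a value of $(I,U_I)$ for which this bound holds conditionally. Then $X$ and $Y$ are independent. Each of the
pairs $(X,U)$ and $(Y,V)$ is independent of $I$, and fixing $U_I=V_I$ conditions it on an event of probability
$2^{-|I|}$. So the deficit grows by at most $|I|\le1000\rho n$.
\end{proof}

\begin{lemma}[Restoring stability]\label{lem:restore}
Let $\xi$ be a product distribution with $\Pr_\xi[F=1,\ w\ge t]\ge1/100$. Then there is a stable distribution
with $\E w\ge t-\rho/4$ whose deficit exceeds that of $\xi$ by at most $O(d)$.
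\end{lemma}

\begin{proof}
On an input drawn from $\xi$, run the protocol for $F$. Then exchange $\lceil64000/\rho^2\rceil$ public random
coordinates to obtain an estimate $\hat w$ with $\E(w-\hat w)^2\le\rho^2/64000$. The total cost is $C=O(d)$.
Let $\Pi$ consist of the public coins and the transcript. Given $\Pi$, the input is distributed as $\xi$
conditioned on a rectangle $R_\Pi$. Each of the following five events has probability at most $10^{-3}$:
\begin{gather*}
  \text{the protocol errs},\qquad|w-\hat w|>\rho/8,\qquad\xi(R_\Pi)<10^{-3}2^{-C},\\
  \Pr[\text{the protocol errs}\mid\Pi]>10^{-3},\qquad\E[(w-\hat w)^2\mid\Pi]>\rho^2/64.
\end{gather*}
For the third, use that there are at most $2^C$ transcripts for each choice of coins. For the second and the
last two, use Markov's inequality. So some outcome has $F=1$ and $w\ge t$ and avoids all five events. Its
transcript has output $1$ and $\hat w\ge t-\rho/8$. Under $\xi$ conditioned on $R_\Pi$, we therefore have
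$\E F\ge1-10^{-3}$, $\Var w\le\rho^2/64$, and $\E w\ge\hat w-\rho/8\ge t-\rho/4$. The deficit grows by at most
$C+10$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
By \cite[Theorem~1.1]{DGH}, every disambiguation of $\GHD_{n,\eps_0}$ has randomized complexity
$\Omega_{\eps_0}(n^{2/3})$. Our $F$ is such a disambiguation, so we may assume $\eps\le10^{-13}$. The function
$1-F(x,-y)$ is also a disambiguation of $\GHD_{n,\eps}$, of the same complexity, so we may assume that
$\E F\ge1/2$ on uniform inputs. As $\eps\ge n^{-1/2}$, Chebyshev's inequality gives
$\Pr[F=1,\ w\ge-2\eps]\ge1/4$ on these inputs. Lemma~\ref{lem:restore} now yields a stable distribution with
$\E w\ge-2\eps-\rho/4$ and deficit $O(d)$.

While the deficit is at most $10^{-8}n$, apply Lemma~\ref{lem:raise} and then Lemma~\ref{lem:restore}. Each
round gives a stable distribution and raises $\E w$ by at least $\rho/4$. No stable distribution has
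$\E w\ge\eps+2\rho$, since Chebyshev's inequality would give $w\ge\eps$, and hence $F=0$, with probability at
least $3/4$. So the deficit exceeds $10^{-8}n$ within $12\eps/\rho+9$ rounds. Thus
\[
  10^{-8}n\le\Bigl(\frac{12\eps}{\rho}+10\Bigr)\bigl(1000\rho n+O(d)\bigr)
  \le3\cdot10^{-9}n+O\bigl(d+\eps d^{3/2}\bigr).
\]
It follows that $d=\Omega(\min\{n,(n/\eps)^{2/3}\})=\Omega((n/\eps)^{2/3})$. Reducing the error from $1/3$ to
$10^{-6}$ costs only a constant factor.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AW} S.~Aaronson and A.~Wigderson. Algebrization: a new barrier in complexity theory.
\emph{ACM Trans. Comput. Theory}, 1(1), 2009.

\bibitem{CR} A.~Chakrabarti and O.~Regev. An optimal lower bound on the communication complexity of
Gap-Hamming-Distance. \emph{SIAM J. Comput.}, 41(5), 2012.

\bibitem{CLORS} L.~Chen, Z.~Lu, I.~C.~Oliveira, H.~Ren, and R.~Santhanam. Polynomial-time pseudodeterministic
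construction of primes. In \emph{FOCS}, 2023.

\bibitem{CT} L.~Chen and R.~Tell. Hardness vs randomness, revised: uniform, non-black-box, and instance-wise.
In \emph{FOCS}, 2021.

\bibitem{CCPV} M.~Chen, S.~Chakraborty, A.~Pavan, and N.~V.~Vinodchandran. Pseudodeterministic approximation of
frequency moments requires linear space. arXiv:2612.17953, 2026.

\bibitem{DGH} Y.~Dahiya, M.~G\"o\"os, N.~Harms, H.~Hatami, P.~Hatami, S.~Lovett, and W.~Yuan. Communication
complexity of disambiguations of Gap Hamming Distance. arXiv preprint, November 2026.

\bibitem{GG} E.~Gat and S.~Goldwasser. Probabilistic search algorithms with unique answers and their
cryptographic applications. ECCC TR11-136, 2011.

\bibitem{Gav} D.~Gavinsky. Unambiguous parity-query complexity. arXiv:2401.11274, 2024.

\bibitem{GSTW} U.~Girish, M.~Sinha, A.~Tal, and K.~Wu. Fourier growth of communication protocols for XOR
functions. In \emph{FOCS}, 2023. arXiv:2307.13926.

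\bibitem{GHR} M.~G\"o\"os, N.~Harms, A.~Riazanov, A.~Sofronova, D.~Sokolov, and W.~Yuan. Pseudodeterministic
communication complexity. arXiv:2511.04794, 2025.

\bibitem{New} I.~Newman. Private vs.\ common random bits in communication complexity.
\emph{Inform. Process. Lett.}, 39(2), 1991.

\bibitem{NW} N.~Nisan and A.~Wigderson. Hardness vs randomness. \emph{J. Comput. Syst. Sci.}, 49(2), 1994.

\bibitem{SU} R.~Shaltiel and C.~Umans. Simple extractors for all min-entropies and a new pseudorandom
generator. \emph{J. ACM}, 52(2), 2005.

\bibitem{TZS} A.~Ta-Shma, D.~Zuckerman, and S.~Safra. Extractors from Reed--Muller codes.
\emph{J. Comput. Syst. Sci.}, 72:786--812, 2006.

\end{thebibliography}

\end{document}
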